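\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\prBPP}{\mathrm{prBPP}}
\newcommand{\prP}{\mathrm{prP}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\acc}{\mathrm{acc}}
\DeclareMathOperator*{\avg}{avg}
\newenvironment{stmt}[1]
  {\par\bigskip\noindent{\scshape #1.}\ \slshape}{\par\bigskip}

\begin{document}

\title{\sc Derandomization is Equivalent to\\
Almost-All-Inputs Hardness\\ with Short Outputs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that promise-BPP equals promise-P if and only if some
polynomial-time function with output length at most $n^{1-\varepsilon}$
is hard on almost all inputs for probabilistic algorithms of a fixed
polynomial running time. An equivalence of this kind was proposed by
Chen and Tell. Earlier results needed the hard function to have small
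depth, or to remain hard in the presence of leakage. Our algorithm uses
the function as a black box and feeds its earlier values back into its
input. As a consequence, deterministically avoiding the heavy elements
of a samplable distribution is equivalent to general derandomization.
For functions with $n$ output bits the equivalence remains open. Here we
show, again without a depth bound, that hardness with polynomially small
success probability gives derandomization in time
$2^{2^{O(\sqrt{\log n})}}$ on all inputs.
\end{abstract}

\section{Introduction}\label{intro}

Which lower bounds are needed to remove randomness from efficient
algorithms? Exponential circuit lower bounds for E suffice to give
$\prBPP=\prP$, the promise version of $\mathrm{BPP}=\mathrm{P}$
\cite{NW94,IW97}, but they are not known to be necessary. Chen and Tell
\cite{CT21} introduced a uniform assumption which is necessary. Call a
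function $f:\bits^*\to\bits^*$ {\em $(t,\delta)$-hard} if every
probabilistic algorithm $M$ running in time $O(t(n))$ satisfies
\[
  \Pr[M(x)=f(x)]\;<\;\delta(|x|)
  \qquad\text{for all but finitely many }x .
\]
This is called hardness on {\em almost all inputs}. Chen and Tell showed
that $\prBPP=\prP$ yields, for every $c$, an $(n^c,\frac23)$-hard
function in the class $\FP$ of polynomial-time functions. They proved
the converse for length-preserving functions that have logspace-uniform
circuits of polynomial size and depth $n^2$. They suggested that
derandomization is equivalent to almost-all-inputs hardness alone, with
no condition on how the function is computed. See \cite{CT23} for a
survey.

The depth bound enters because their proof reconstructs the computation
of $f$ one layer at a time. Later characterizations of $\prBPP=\prP$
avoid it by changing the assumption. Liu and Pass \cite{LP23} require
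$f(x)$ to remain hard when the algorithm is also given, say,
$\sqrt{|x|}$ bits of efficiently computed information about $f(x)$
itself. Other characterizations use Levin--Kolmogorov complexity
\cite{LP22}, lossy compression \cite{Kor22}, refuters \cite{CTW23}, or
the transformation of distinguishers into predictors \cite{LPT24}.

We prove the equivalence for the plain notion of hardness, provided that
the output is polynomially shorter than the input.

\begin{stmt}{Theorem 1}
There is a constant $c$ for which the following are equivalent.
\begin{enumerate}
\item[(i)] $\prBPP=\prP$.
\item[(ii)] For some $\varepsilon>0$ there is an
  $(n^c,\frac23)$-hard $f\in\FP$ with $|f(x)|\le|x|^{1-\varepsilon}$.
\item[(iii)] For every integer $d\ge1$ there is an $(n^d,n^{-d})$-hard
  $f\in\FP$ with $|f(x)|=O(\log|x|)$.
\end{enumerate}
\end{stmt}

The new implication is (ii)$\Rightarrow$(i). Some bound on the output
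length is needed, since a function with $n^{c+1}$ output bits is hard
for a trivial reason. Our bound falls short of the length-preserving
case, which we do not settle. For that case Theorem 2 gives a
subexponential derandomization.

The proof combines three known devices. A pseudorandom set is built one
coordinate at a time and analyzed by Yao's hybrid argument \cite{Yao82},
as in \cite{GW00,Gol11}. Goldreich \cite{Gol11} chooses each coordinate
by solving a BPP search problem, which presupposes derandomization. We
take the coordinate to be a codeword of a list-decodable code
\cite{Sud97,STV01,TZ04}, so that only a short list of choices is bad.
Finally, a function that avoids one value is turned into one that avoids
a list by forming tuples. This device comes from the theory of
diagonally noncomputable functions \cite{KMS11}, where the size of the
values also governs how much randomness can be extracted \cite{GM11}.
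The three fit together because the length of the list does not depend on
the length of the messages.

Section \ref{appl} gives two applications. The algorithms are defined in
Section \ref{alg} and analyzed in Section \ref{ana}, which completes the
proof of Theorem 1. Section \ref{model} examines how much hardness is
really used. Section \ref{long} treats length-preserving functions.
Section \ref{gen} covers other time bounds and average-case hardness,
and Section \ref{conc} concludes.

\section{Applicability}\label{appl}

Lu, Oliveira, Ren and Santhanam \cite{LORS24} introduced the search
problem {\em $\delta$-Heavy Avoid}. The input is a circuit with $N$
output bits. The task is to find an $N$-bit string which the circuit, on
a random input, produces with probability less than $\delta(N)$. They
showed that a deterministic algorithm that is efficient in both time and
depth implies $\mathrm{BPP}=\mathrm{P}$. Without the depth condition
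they obtained a weaker simulation on infinitely many input lengths.
Theorem 1 removes the depth condition. (They also study implicitly
represented samplers, which we do not consider.)

\begin{stmt}{Corollary}
Let $N^{-O(1)}\le\delta(N)\le\frac23$. Then $\delta$-Heavy Avoid can be
solved in deterministic polynomial time, for all large $N$, if and only
if $\prBPP=\prP$.
\end{stmt}

Suppose the problem can be solved. Let $M_1,M_2,\dots$ be a standard
enumeration of the probabilistic machines. Given $x$ of length $n$, put
$N=\lfloor n^{1/4}\rfloor$. For each $i\le N$ form the circuit that runs
$M_i(x)$ for $n^{c+1}$ steps and returns the $i$th block of $N$ bits of
the output, reading missing bits as zeros. Let $y_i$ be the solution
found for this circuit, and put $f(x)=y_1\cdots y_N$. Then
$|f(x)|\le\sqrt n$. A run of $M_i$ that prints $f(x)$ has $y_i$ as its
$i$th block. So $f$ is $(n^c,\frac23)$-hard, and Theorem 1 applies.

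Conversely, suppose $\prBPP=\prP$ and $\delta(N)\ge N^{-d}$. Estimate
the probabilities of the first $4N^d$ strings to within $N^{-d}/4$. The
string with the least estimate has probability at most $3N^{-d}/4$. This
proves the corollary.

The second application is hardness amplification. In (ii) an algorithm
may print $f(x)$ with probability $0.6$ on every input, and a slightly
slower algorithm may always print it. Nevertheless (iii) follows. The
output shrinks to logarithmic length, the time bound grows to any
polynomial, and the success probability drops to any inverse polynomial.

\section{The Deterministic Algorithm}\label{alg}

Let $D$ be a circuit with $m\ge1$ inputs, one output, and description
length $|D|\ge m$. Write $\acc(D)$ for its acceptance probability. The
problem CAPP is to approximate $\acc(D)$ to within $\frac1{10}$. We use
two standard facts. First, $\prBPP=\prP$ if and only if CAPP has a
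deterministic polynomial-time algorithm. Second, approximation to within
$1/t$ reduces to CAPP in time polynomial in $|D|$ and $t$.

The algorithm fills a table with polynomially many rows, column by
column. It then evaluates $D$ on the rows. Each new column encodes
values of $f$ on inputs that describe all earlier columns. If the column
were bad, a probabilistic algorithm could recover one of these values
from the corresponding input.

\paragraph{The code.}
The parameters are a message length $k\ge1$, a symbol length $L\ge1$,
and a threshold $\theta\le\frac12$ with $1/\theta$ a positive integer.
Let $q$ be the least power of two with
\begin{equation}\label{q}
  q\;>\;2^{L+5}k/\theta^4 .
\end{equation}
Fix a surjective $\F_2$-linear map $\pi:\F_q\to\bits^L$. For a message
$w\in\bits^k$ let $P_w\in\F_q[X]$ be the polynomial of degree less than
$k$ whose coefficients are the bits of $w$. The positions of the code
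form the set $I=\F_q^2$. The symbol at position $i=(\alpha,\beta)$ is
\[
  E_i(w)\;=\;\pi\bigl(\beta\,P_w(\alpha)\bigr).
\]
A {\em weight function} is a map $a:I\times\bits^L\to[-1,1]$ with
$\sum_s a(i,s)=0$ for every $i$. We put
\[
  a[w]=\avg_{i\in I}\,a(i,E_i(w)),\qquad
  \Lambda(a)=\{w\in\bits^k:\ |a[w]|\ge\theta\}.
\]
The following lemma is a form of the usual list decoding of concatenated
Reed--Solomon codes. We prove it in Section \ref{ana}, since the exact
bound matters.

\begin{stmt}{Lemma 1}
Every weight function satisfies $|\Lambda(a)|\le2^{L+1}/\theta^2$. If
$a$ is rational, $\Lambda(a)$ can be computed deterministically in time
polynomial in $q$ and the length of the entries of $a$.
\end{stmt}

\paragraph{Tables.}
For a string $u$, extend $u$ by random bits and let $p(u)$ be the
probability that $D$ accepts the first $m$ bits of the result. A
{\em table} is a family $T=(u_i)_{i\in I}$ of strings of equal length.
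Its {\em value} is $p(T)=\avg_i p(u_i)$. Appending the codeword of a
message $w$ gives the table $Tw=(u_iE_i(w))_{i\in I}$. Define
\[
  a_T(i,s)\;=\;p(u_is)-p(u_i).
\]
Since $p(u)=\avg_s p(us)$, this is a weight function, and
\begin{equation}\label{drift}
  p(Tw)-p(T)\;=\;a_T[w].
\end{equation}

A probabilistic algorithm can {\em estimate $a_T$ with accuracy $\eta$}
as follows. It computes an empirical frequency $\tilde p(u_is)$ for each
$p(u_is)$ from $O(\eta^{-2}\log q)$ samples, and sets
\[
  \tilde a(i,s)\;=\;\tilde p(u_is)-\avg_{s'}\tilde p(u_is').
\]
The result is always a weight function. There are $q^22^L\le q^3$
frequencies. By the Chernoff bound, with probability at least $\frac23$
all of them are within $\eta/2$ of the truth. In that case
\begin{equation}\label{est}
  \bigl|\tilde a[w]-a_T[w]\bigr|\;\le\;\eta
  \qquad\text{for all messages }w .
\end{equation}

\paragraph{Parameters.}
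A circuit $D$ and a block length $b$ determine
\begin{gather*}
  L=1,\qquad \theta=\frac1{20m},\qquad R=\frac4{\theta^2},\qquad
  \eta=\frac{\theta}{3(R+1)},\\
  V=\{0,\dots,R\}\times\{1,\dots,R\},\qquad k=|V|\,b .
\end{gather*}
Thus $R$ is the bound of Lemma 1. Neither $R$ nor $V$ depends on $b$. We
regard a message as a sequence of $b$-bit blocks indexed by $V$. A block
stores a string $y$ of length less than $b$ in the form $y10\cdots0$.
Tuples $\langle\cdots\rangle$ are encoded in a self-delimiting way with
linear overhead.

Let $|f(x)|\le|x|^{1-\varepsilon}$. After decreasing $\varepsilon$ we
may assume that $1/\varepsilon$ is an integer.

\bigskip\noindent{\bf Algorithm $G_f(D)$}
\begin{enumerate}\itemsep=0ex
\item Put $n:=|D|^{6/\varepsilon}$ and $b:=n^{1-\varepsilon}+1$. Let
  $T_0$ be the table of empty strings.
\item For $j:=1,\dots,m$:
  \begin{enumerate}\itemsep=0ex
  \item For every $v\in V$ let $x_{j,v}$ be
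    $\langle D,1^b,w_1\cdots w_{j-1},v\rangle$, padded with zeros to
    length $n$.
  \item Let $w_j$ be the message whose block $v$ stores $f(x_{j,v})$,
    for all $v\in V$.
  \item Put $T_j:=T_{j-1}w_j$.
  \end{enumerate}
\item Print the fraction of rows of $T_m$ accepted by $D$.
\end{enumerate}

The second algorithm is probabilistic. It is used only in the analysis,
and it depends neither on $f$ nor on $\varepsilon$.

\bigskip\noindent{\bf Algorithm $U(x)$}
\begin{enumerate}\itemsep=0ex
\item Read a prefix $\langle D,1^b,W,v\rangle$ of $x$, where
  $v=(g,r)\in V$.
\item Cut $W$ into messages of length $k$. Append their codewords to the
  table of empty strings, and call the result $T$.
\item Compute an estimate $\tilde a$ of $a_T$ with accuracy $\eta$.
\item Compute $\Lambda(\tilde a)$ and keep the messages $w$ with
  \[ |\tilde a[w]|\;\ge\;\tau_g:=\theta+(3g+\tfrac32)\eta . \]
\item Take the $r$th of these messages in lexicographic order, and print
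  the string stored in its block $v$.
\end{enumerate}
If one of the steps cannot be carried out, $U$ halts without output.

\section{Error and Time Analysis}\label{ana}

\noindent A) {\em Proof of Lemma 1.}
On real functions of $(\beta,s)\in\F_q\times\bits^L$ use the inner
product $(h,h')=\avg_\beta\sum_s h(\beta,s)h'(\beta,s)$. For
$\gamma\in\F_q$ let
\[
  \chi_\gamma(\beta,s)\;=\;\mathbf 1[s=\pi(\beta\gamma)]-2^{-L}.
\]
Then $(\chi_\gamma,\chi_{\gamma'})
=\Pr_\beta[\pi(\beta(\gamma-\gamma'))=0]-2^{-L}$. Hence the
$\chi_\gamma$ are pairwise orthogonal and have norm at most $1$. Write
$a_\alpha(\beta,s)=a((\alpha,\beta),s)$, so that
$\|a_\alpha\|^2\le2^L$. Because $a$ sums to zero over $s$, we have
\[
  \varphi_\alpha(\gamma):=(a_\alpha,\chi_\gamma)
  =\avg_\beta a_\alpha(\beta,\pi(\beta\gamma))\in[-1,1],
  \qquad
  a[w]=\avg_\alpha\varphi_\alpha(P_w(\alpha)).
\]

We first bound $\lambda=|\Lambda(a)|$. Let $\sigma_w$ be the sign of
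$a[w]$ and put
$h_\alpha=\sum_{w\in\Lambda(a)}\sigma_w\chi_{P_w(\alpha)}$. Two distinct
polynomials $P_w$ agree at fewer than $k$ points, so
$\avg_\alpha\|h_\alpha\|^2\le\lambda+\lambda^2k/q$. The Cauchy--Schwarz
inequality and (\ref{q}) give
\[
  \lambda^2\theta^2
  \;\le\;\Bigl(\avg_\alpha\,(a_\alpha,h_\alpha)\Bigr)^2
  \;\le\;2^L\bigl(\lambda+\lambda^2k/q\bigr)
  \;\le\;2^L\lambda+\tfrac12\lambda^2\theta^2 .
\]
Therefore $\lambda\le2^{L+1}/\theta^2$.

To compute the list we use polynomial reconstruction \cite{Sud97,GS99}:
{\em given a set $Z\subseteq\F_q^2$ and positive integers $k<q$ and $t$
with $t^2>2k|Z|$, one can find, deterministically and in time polynomial
in $q$, all polynomials of degree at most $k$ whose graphs contain at
least $t$ points of $Z$.} The points of $Z$ need not have distinct first
coordinates. Take
\[
  Z=\{(\alpha,\gamma):|\varphi_\alpha(\gamma)|\ge\theta/2\},
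  \qquad t=\lceil\theta q/2\rceil .
\]
Bessel's inequality gives $\sum_\gamma\varphi_\alpha(\gamma)^2\le2^L$
for each $\alpha$, so $|Z|\le2^{L+2}q/\theta^2$. Together with (\ref{q})
this implies $t^2>2k|Z|$. Let $w\in\Lambda(a)$, and let $\rho$ be the
fraction of $\alpha$ with $(\alpha,P_w(\alpha))\in Z$. Then
$\theta\le|a[w]|\le\rho+\theta/2$. So the graph of $P_w$ contains at
least $t$ points of $Z$, and $P_w$ is found. It remains to test each
polynomial found for being of the form $P_w$ with $|a[w]|\ge\theta$. The
field and the set $Z$ can be constructed by exhaustive search within the
time bound. This proves Lemma 1.

\medskip\noindent B) {\em Lengths and running times.}
We have $|V|=O(m^4)$. The tuple in step 2(a) of $G_f$ therefore has
length $O(|D|+m|V|b)=O(|D|^5b)=O(n/|D|)$. It fits into $n$ bits once
$|D|$ exceeds a constant. The algorithm $G_f$ evaluates $f$ on
$m|V|=O(m^5)$ inputs of length $n$. Its other work takes time polynomial
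in $|D|$.

Let $z$ be the length of the prefix that $U$ reads. Both $m$ and $b$ are
at most $z$. So $k$, $q$ and $1/\eta$ are bounded by fixed polynomials
in $z$. By Lemma 1, $U$ runs in time $O(z^c)\le O(|x|^c)$ for an
absolute integer constant $c$.

\medskip\noindent C) {\em The error.}
The next lemma makes no assumption on $f$ apart from the length bound.

\begin{stmt}{Lemma 2}
If $|p(T_j)-p(T_{j-1})|\ge2\theta$, then there is a $v\in V$ with
$\Pr[U(x_{j,v})=f(x_{j,v})]\ge\frac23$.
\end{stmt}

Put $T=T_{j-1}$. This is the table that $U$ builds on input $x_{j,v}$,
whatever $v$ is. The $R+1$ intervals
\[
  \bigl[\,\theta+3g\eta,\ \theta+3(g+1)\eta\,\bigr),\qquad g=0,\dots,R,
\]
partition $[\theta,2\theta)$. By Lemma 1, at most $R$ messages have
$|a_T[w]|\ge\theta$. So for some $g$ the $g$th interval contains none of
the numbers $|a_T[w]|$. Its midpoint is $\tau_g$, and all of these
numbers are at distance at least $\frac32\eta$ from $\tau_g$. Let
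\[
  S=\{w:\ |a_T[w]|\ge\tau_g\}.
\]
Since $\tau_g>\theta$, we have $|S|\le R$. Since $\tau_g<2\theta$, the
hypothesis and (\ref{drift}) give $w_j\in S$. Let $r$ be the rank of
$w_j$ in the lexicographic order of $S$, and put $v=(g,r)$. This choice
is not circular, because $w_j$ was formed from all $v\in V$ before any
one of them was singled out.

Now run $U$ on $x_{j,v}$. With probability at least $\frac23$ the
estimate satisfies (\ref{est}). In that event
$|\tilde a[w]|\ge\tau_g$ holds exactly for the messages $w\in S$. All of
them lie in $\Lambda(\tilde a)$, so step 4 keeps exactly $S$. Step 5
selects $w_j$ and prints the string in its block $v$, which is
$f(x_{j,v})$. This proves Lemma 2.

\medskip\noindent D) {\em Proof of Theorem 1.}

(ii)$\Rightarrow$(i). By hardness, $\Pr[U(x)=f(x)]<\frac23$ for all
sufficiently long $x$. If $|D|$ is large, Lemma 2 then shows that each
column changes the value of the table by less than $2\theta$. We have
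$p(T_0)=\acc(D)$. The rows of $T_m$ have length $m$, so $p(T_m)$ is the
output of $G_f$. Hence
\[
  |G_f(D)-\acc(D)|\;<\;2\theta m\;=\;\tfrac1{10}.
\]
The finitely many small circuits are evaluated on all inputs. By B),
this solves CAPP in deterministic polynomial time.

(i)$\Rightarrow$(iii). This is the diagonalization of \cite{CT21} with
our parameters. For large $n=|x|$ let $Y$ be the set of strings of
length $\lceil\log_2(4n^{d+1})\rceil$. For $y\in Y$ put
\[
  Q(y)=\sum_{i\le n}
  \Pr[M_i(x)\text{ prints }y\text{ within }n^{d+1}\text{ steps}].
\]
The sum of all $Q(y)$ is at most $n$, so some $Q(y)$ is at most
$n^{-d}/4$. By (i) we can approximate every $Q(y)$ to within $n^{-d}/4$
in deterministic polynomial time. Let $f(x)$ be the first $y$ with the
least estimate. Then $Q(f(x))\le3n^{-d}/4$. Every machine with running
time $O(n^d)$ is included in the sum, and runs to completion, once $n$
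is large. So $f$ is $(n^d,n^{-d})$-hard.

(iii)$\Rightarrow$(ii). Take $d=c$ and $\varepsilon=\frac12$, and change
$f$ on finitely many inputs to meet the length bound. This completes the
proof.

\section{Assumptions on the Hard Function}\label{model}

The implication (ii)$\Rightarrow$(i) uses hardness against the single
machine $U$. It never inspects a program for $f$, and it remains valid
if all circuits and machines have access to a common oracle. The choice
among the usual polynomially related machine models affects only the
value of $c$.

For shorter outputs, hardness against linear time is enough. Suppose
$f\in\FP$ is $(n,\frac23)$-hard and $|f(x)|\le|x|^{1/(2c)}$. In step 1
of $G_f$ put $n:=|D|^{12c}$ and $b:=|D|^6+1$. The tuples now have length
$O(|D|^{11})$. Since $U$ does not read the padding, it takes
$O(|D|^{11c})$ steps on each $x_{j,v}$, which is at most $n$ for large
$|D|$. So Lemma 2 also holds for the linear-time machine that stops $U$
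after $|x|$ steps. Again $\prBPP=\prP$ follows.

\section{Length-Preserving Functions}\label{long}

If $|f(x)|=|x|$, an input that records the earlier values of $f$ doubles
in length with every column. Polynomial time then permits only
logarithmically many columns. We compensate in two ways. Each column
supplies logarithmically many bits per row, and the resulting saving of
random bits is applied recursively. There is no room for the tuples
indexed by $V$, so we assume a smaller success probability instead.

\begin{stmt}{Theorem 2}
There is a constant $c'$ with the following property. Suppose that for
some $\varepsilon>0$ there is a length-preserving
$(n^{c'},n^{-\varepsilon})$-hard $f\in\FP$. Then CAPP for a circuit $D$
with $m\ge2$ inputs can be solved deterministically
\begin{enumerate}
\item[(i)] in time $|D|^{2^{O(\sqrt{\log m})}}$, and
\item[(ii)] in polynomial time if $m\le(\log|D|)^{O(1)}$.
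\end{enumerate}
In particular, every problem in $\prBPP$ can be solved on all inputs in
deterministic time $2^{2^{O(\sqrt{\log n})}}$.
\end{stmt}

The hypothesis is still necessary for $\prBPP=\prP$. To see this, pad
the members of $Y$ to length $n$ in the proof of (i)$\Rightarrow$(iii).

For the proof assume $\varepsilon\le1$ and put
$A=\lceil11/\varepsilon\rceil$. Throughout, $\ell$ is an integer with
$|D|\le2^\ell$ and $\ell\ge\ell^*$, where $\ell^*$ is a sufficiently
large constant depending on $f$ and $\varepsilon$.

\medskip\noindent A) {\em Producing $\ell^2$ bits from $O(\ell)$ bits.}
Put $N=2^{A\ell}$ and use the code with
\[
  L=\ell,\qquad\theta=2^{-4\ell},\qquad k=2^\ell N .
\]
Shorter messages are filled up with zeros. The number $q^2$ of positions
is a power of two. By (\ref{q}) it is at most $2^{B\ell}$, where
$B=2A+48$. Let $u$ be a string of length less than $m$.

\bigskip\noindent{\bf Algorithm $H_f(D,u,\ell)$}
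\begin{enumerate}\itemsep=0ex
\item Let $x_1$ be $\langle D,u,\ell,N\rangle$, padded with zeros to
  length $N$. Let $T_0$ be the table in which every row is $u$.
\item For $j:=1,\dots,\ell$ put $w_j:=f(x_j)$, \ $x_{j+1}:=x_jw_j$, \
  and $T_j:=T_{j-1}w_j$.
\item Print $T_\ell$.
\end{enumerate}
Here $|x_j|=|w_j|=2^{j-1}N\le k$. The running time is $2^{O(\ell)}$, and
every row of $T_\ell$ extends $u$ by $\ell^2$ bits.

\bigskip\noindent{\bf Algorithm $U'(x)$}
\begin{enumerate}\itemsep=0ex
\item Read a prefix $\langle D,u,\ell,N\rangle$ of $x$. Check that
  $2^\ell\le N$ and that $|x|=2^{j-1}N$ for some $j$ with
  $1\le j\le\ell$.
\item Cut the part of $x$ after the first $N$ bits into strings
  $w_1,\dots,w_{j-1}$ of lengths $N,2N,4N,\dots$, and build $T_{j-1}$.
\item Compute an estimate $\tilde a$ of $a_{T_{j-1}}$ with accuracy
  $\theta$, and the list $\Lambda(\tilde a)$.
\item Choose $r\in\{1,\dots,2^{9\ell+1}\}$ uniformly. Print the first
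  $|x|$ bits of the $r$th member of the list.
\end{enumerate}
Again the algorithm halts without output if a step fails. The checks in
step 1 ensure $2^L\le|x|$, $1/\theta\le|x|^4$ and $k\le|x|^2$. So $U'$
runs in time $O(|x|^{c'})$ for an absolute constant $c'$.

Suppose $|p(T_j)-p(T_{j-1})|\ge2\theta$. By (\ref{drift}) and
(\ref{est}), the list computed by $U'(x_j)$ contains the message $w_j$
with probability at least $\frac23$. By Lemma 1 the list has at most
$2^{9\ell+1}$ members. Hence
\[
  \Pr[U'(x_j)=f(x_j)]\;\ge\;\tfrac23\,2^{-9\ell-1}
  \;\ge\;2^{-11\ell}\;\ge\;N^{-\varepsilon}\;\ge\;|x_j|^{-\varepsilon}.
\]
For large $\ell^*$ this contradicts the hardness of $f$. Summing over
$j$, we obtain for every $u$ with $|u|<m$
\begin{equation}\label{block}
  \bigl|p(H_f(D,u,\ell))-p(u)\bigr|\;\le\;2\ell\theta\;\le\;2^{-2\ell}.
\end{equation}

\medskip\noindent B) {\em Reducing the number of inputs.}
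Put $h=\lceil m/\ell^2\rceil$. Consider the following computation on
input $(i_1,\dots,i_h)\in I^h$. Start with the empty string $u^0$. For
$t=1,\dots,h$ let $u^t$ be row $i_t$ of $H_f(D,u^{t-1},\ell)$. Finally
evaluate $D$ on the first $m$ bits of $u^h$.

This computation is deterministic and takes time $2^{O(\ell)}$. So in
time $2^{O(\ell)}$ we can write it as a circuit $D'$ with
$|D'|\le2^{C\ell}$, for an integer constant $C\ge2$. The circuit $D'$
has at most $B\ell\lceil m/\ell^2\rceil$ inputs. On a uniformly random
input, (\ref{block}) shows that the expectations of $p(u^t)$ and
$p(u^{t-1})$ differ by at most $2^{-2\ell}$. We have $p(u^0)=\acc(D)$,
and the expectation of $p(u^h)$ is $\acc(D')$. As $h\le m\le2^\ell$,
\begin{equation}\label{round}
  |\acc(D')-\acc(D)|\;\le\;2^{-\ell}.
\end{equation}

\medskip\noindent C) {\em Iteration.}
We may assume $\ell^*\ge4B^2$. Put
$\ell_0=\max(\ell^*,\lceil\log_2|D|\rceil)$ and $\ell_t=C^t\ell_0$. Let
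$D_0=D$, and obtain $D_{t+1}$ from $D_t$ by B) with $\ell=\ell_t$. This
is allowed, since $|D_t|\le2^{\ell_t}$ by induction. Let $m_t$ be the
number of inputs of $D_t$. As long as $m_t>\ell_t^2$ we have
\[
  m_{t+1}\;\le\;2Bm_t/\ell_t\;\le\;m_t/\sqrt{\ell_t}.
\]
Let $r$ be the first index with $m_r\le\ell_r^2$. Then $D_{r+1}$ has at
most $B\ell_r$ inputs, and we compute $\acc(D_{r+1})$ by trying all
assignments. By (\ref{round}) the result differs from $\acc(D)$ by at
most $\sum_t2^{-\ell_t}<\frac1{10}$. The total time is
$2^{O(\ell_r)}=|D|^{O(C^r)}$. Since $m_r\ge1$,
\[
  \ell_0^{\,r}\,C^{\,r(r-1)/2}\;=\;\prod_{t<r}\ell_t\;\le\;m^2 .
\]
The second factor on the left gives $r=O(\sqrt{\log m})$, which proves
(i). The first gives $r\le2\log m/\log\ell_0$. This is bounded if
$m\le(\log|D|)^{O(1)}$, which proves (ii). For a problem in $\prBPP$,
both $m$ and $|D|$ are polynomial in the input length, and the last
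assertion of Theorem 2 follows from (i).

\section{Generalizations}\label{gen}

The two reductions behind Theorem 1 lose only polynomial factors. If the
function in (ii) is computable in nondecreasing time $F(n)\ge n$, then
$G_f$ solves CAPP in time $|D|^{O(1)}F(|D|^{O(1)})$. If CAPP can be
solved in time $F$, then the functions in (iii) are computable in time
$n^{O(1)}F(n^{O(1)})$. For example, $\prBPP$ has quasipolynomial-time
deterministic algorithms if and only if there is an $(n^c,\frac23)$-hard
function with output length at most $\sqrt n$ that is computable in
quasipolynomial time.

Lemma 2 also applies to each circuit separately. Let $f\in\FP$ obey the
length bound, whether or not it is hard. Suppose that $G_f$ errs by more
than $\frac1{10}$ with probability $\rho$ over an efficiently samplable
distribution of circuits of a large size $s$. Sample a circuit, run
$G_f$, and choose one of its $O(s^5)$ queries at random. With
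probability $\Omega(\rho/s^5)$ this gives an input $x$ on which $U$
prints $f(x)$ with probability at least $\frac23$. So if such inputs are
infeasible to find, then so are circuits on which $G_f$ errs.

\section{Summary \& Conclusions}\label{conc}

Derandomizing $\prBPP$ is equivalent to the existence of a
polynomial-time function with short outputs that is hard on almost all
inputs. No bound on depth and no resilience to leakage is needed. In
particular, it suffices to be able to name, for a given sampler, one
string that it prints with probability less than $\frac23$.

For length-preserving functions we obtained only a subexponential
simulation, and only from hardness with success probability
$n^{-\varepsilon}$. Our method must keep the earlier values of $f$
inside the next input, and for such functions they soon cease to fit.
Whether every length-preserving $(n^c,\frac23)$-hard function in $\FP$
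yields $\prBPP=\prP$, for a suitable constant $c$, remains open.

\end{document}
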